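\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathcal X}
\newcommand{\oo}{\mathfrak o}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Shalika periods on unitary groups]{Shalika periods on unitary groups and the formula of Waldspurger in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
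We compute the Shalika periods of every generic cuspidal representation of $\U(n,n)$ over a number field, with no local hypotheses. The period is a sum, over the representations $\tau$ of $\GL_{2n}$ of symplectic type having the same base change, of $L(1,\tau,\wedge^2\otimes\eta)$ times local functionals. This gives a formula of Waldspurger type, with an arbitrary character, for $\U(n)\times\U(n)\backslash\U(2n)$. The fundamental lemma is proved with rank $n$ versions of Sakellaridis's transfer operator and functional equation for orbital integrals. The spectrum is separated by a limit of Rankin--Selberg Hecke operators.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{The problem of higher rank}
Waldspurger \cite{Wa} expressed the square of a toric period on $\GL_2$ as a central $L$-value times local factors. Sakellaridis \cite{Sa} deduced this formula from the one for Whittaker coefficients. His proof rests on two operators on orbital integrals, both built from Fourier transforms and birational maps: a transfer operator, and an operator reflecting the functional equation of the $L$-function. He asked whether such operators exist in higher rank, the purpose being to reach open cases of the period conjecture of \cite{SV}. Here we construct analogs of both, in every rank, for unitary groups, and use them to prove new period formulas.

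\subsection{Unitary Shalika periods}\label{ssmain}
Let $E/F$ be a quadratic extension of number fields, with conjugation $c$ and quadratic character $\eta$. Let $\psi$ be a non-trivial character of $\A/F$. Write $A^*={}^tA^c$, let $\Herm$ be the space of Hermitian $n\times n$ matrices, and let $\Herm^\times$ be the set of invertible ones. Put
$$w=\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix},\quad u(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\quad m(A)=\begin{pmatrix}A&0\\0&A^{*-1}\end{pmatrix},$$
and $G=\U(n,n)=\{g: gwg^*=w\}$. The $m(A)u(X)$ with $A\in\GL_n(E)$, $X\in\Herm$ form the Siegel parabolic $P$. Those with $A$ in the upper unipotent group $N_n(E)$ form a maximal unipotent subgroup $N$, with generic character
$$\psi_N(m(\nu)u(X))=\psi_n(\nu)\psi(X_{nn}),\qquad \psi_n(\nu)=\psi\Big(\sum_i\tr_{E/F}\nu_{i,i+1}\Big).$$

Let $\chi$ be an automorphic character of $\U(1)$. Extend it to a unitary idele class character $\mu$ of $E$, trivial on $\mathbb R_+^\times$, and put $\omega=\mu|_{\A^\times}$. For $\beta\in\Herm^\times(F)$ the \emph{Shalika subgroup} is $H_\beta=\{m(A)u(X):A^*\beta A=\beta\}$. It carries the character $\theta_\beta=\chi(\det A)\psi(\tr\beta X)$, and the period is
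$$\mathcal P_\beta(\varphi)=\int_{[H_\beta]}\varphi(h)\theta_\beta(h)^{-1}dh .$$
All automorphic quotients, taken modulo the split center, carry probability measures.

Let $\pi$ be a $\psi_N$-generic cuspidal representation of $G(\A)$. Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ be its base change to $\GL_{2n}(\A_E)$; the $\Pi_i$ are cuspidal, distinct and conjugate self-dual \cite{KK,Mok}. Let $\mathcal T(\pi)$ be the finite set of isobaric representations $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ of $\GL_{2n}(\A)$ such that $\tau_E\simeq\Pi\otimes\mu^c$ and, for each cuspidal constituent $\tau_j$, the function $L^S(s,\tau_j,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$. Here $S$ is any finite set of places, containing the Archimedean and even ones, outside of which all data are unramified. Put $\Delta_m^S=\prod_{i=1}^mL^S(i,\eta^i)$.

\begin{theorem}\label{main}
(i) Some $\mathcal P_\beta$ is non-zero on $\pi$ if and only if $\mathcal T(\pi)\neq\emptyset$.

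(ii) For $\tau\in\mathcal T(\pi)$ there are functionals $\ell^\beta_{\tau,v}\in\Hom_{H_\beta(F_v)}(\pi_v,\theta_\beta)$, on the Whittaker model of $\pi_v$, with the following property. If $\varphi\in\pi$ has Whittaker function $\prod_vW_v$, with $W_v$ spherical and $W_v(1)=1$ outside of $S$, then
\begin{equation}\label{eqmain}
\mathcal P_\beta(\varphi)=\sum_{\tau\in\mathcal T(\pi)}2^{k-r-1}\,\frac{L^S(1,\tau,\wedge^2\otimes\omega^{-1}\eta)}{\Delta_n^S}\prod_{v\in S}\ell^\beta_{\tau,v}(W_v).
\end{equation}
The functional $\ell^\beta_{\tau,v}$ is determined by $\pi_v$ and the $\tau_{j,v}$ through the local identity \eqref{bessel}.
\end{theorem}

When $\Pi$ is cuspidal, a non-empty $\mathcal T(\pi)$ equals $\{\tau,\tau\otimes\eta\}$. In general, \eqref{eqmain} is a sum over the lifts of the parameter of $\pi$ to the dual group of the spherical variety, as expected from \cite{SV}.

\subsection{The formula of Waldspurger in rank $n$}
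Let $V=V_1\oplus V_2$ be an orthogonal sum of Hermitian spaces of dimension $n$. Let $\sigma$ be a tempered cuspidal representation of $\U(V)$, and for $f\in\sigma$ put
$$\mathcal Q(f)=\int_{[\U(V_1)\times\U(V_2)]}f(h_1h_2)\chi(\det h_1)^{-1}dh_1dh_2 .$$

\begin{theorem}\label{wald}
Suppose that the theta lift of $\sigma$ to $G$, for trivial splitting characters, is a $\psi_N$-generic cuspidal representation $\pi$. Let $p_{\tau,v}$ be the local functionals of \eqref{pdef}. Then for $f=\otimes f_v$, spherical outside of $S$,
\begin{multline*}
\frac{|\mathcal Q(f)|^2}{\langle f,f\rangle}=\frac{\Delta^S_{2n}\,L^S(\frac12,\Pi)}{2^{k+1}(\Delta_n^S)^4L^S(1,\pi,\Ad)}\\
\times\Big|\sum_{\tau\in\mathcal T(\pi)}2^{k-r-1}L^S(1,\tau,\wedge^2\otimes\omega^{-1}\eta)\prod_{v\in S}\frac{p_{\tau,v}(f_v)}{\|f_v\|}\Big|^2 .
\end{multline*}
\end{theorem}

Every tempered $\pi$ with $L(\frac12,\Pi)\neq0$ is such a lift, for a suitable $V$ \cite{Ya}. For $n=1$ the constant and the $L$-values are those of Waldspurger's formula, with an arbitrary character of the torus.

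\subsection{The comparison}
The definitions of \S\ref{ssmain} make sense for the algebra $F\times F$ in place of $E$. Then $G$ becomes $\GL_{2n}$, and $\mathcal P_\beta$ is the period computed by Jacquet and Shalika \cite{JS}. We compare the relative trace formulas for $(H_\beta,\theta_\beta)\backslash G/(N,\psi_N)$ attached to the two algebras. Their base has dimension $n$.

The main local result is the fundamental lemma, Theorem \ref{FL}. As in \cite{Sa}, we deform the basic function to a two-parameter family of non-standard test functions, which insert standard $L$-functions. Their orbital integrals are the image of a product of two Siegel series under an operator $\mathcal F\circ\iota\circ\mathcal F$, where $\mathcal F$ is Fourier transform on Hermitian matrices and $\iota$ is inversion. By Jacquet's inversion formula \cite{J1}, this operator acts on the base through Fourier transforms, birational maps and elementary multipliers, and in the same way for both algebras. The functional equations of the Siegel series then determine the orbital integrals.

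\subsection{Spectral decomposition}
To isolate $\pi$ we insert a Rankin--Selberg $L$-function and extract its residue by a limit of unramified Hecke operators, in the spirit of \cite{La,Ve}. The limit converges in the Schwartz space of the automorphic quotient (Proposition \ref{isolation}). We therefore need no supercuspidal place, no Archimedean multipliers \cite{BPLZZ}, and no transfer at the bad places beyond the regular set.

\subsection{Relation to other methods}
The model for Theorem \ref{main} is the factorization of unitary periods on $\GL_n(E)$ by Jacquet and by Feigon--Lapid--Offen \cite{J3,FLO}, where the local factors are also defined by Bessel identities. The idea of deriving a fundamental lemma for Kloosterman integrals from an uncertainty principle is Jacquet's \cite{J3}.

Furusawa and Morimoto \cite{FM} gave a non-vanishing criterion for Shalika periods on $\mathrm{GU}(2,2)$. Chen and Gan \cite{CG} related $\mathcal P_\beta$ to $\mathcal Q$ by the theta correspondence. Leslie, Xiao and Zhang \cite{LXZ} proved a non-vanishing criterion for $\mathcal Q$, with $\chi=1$ and under local hypotheses, by a different trace formula. Mao and Wan \cite{MW} proved the fundamental lemma between our split side and the Kuznetsov formula of $\mathrm{SO}_{2n+1}$; we do not use it.

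Three things are not done here. We do not treat the non-generic members of the packet of $\pi$. We do not identify $\ell^\beta_{\tau,v}$ with the Plancherel normalization of \cite{SV} at the ramified places. Finally, our global comparison is orbit by orbit, so we do not prove a Poisson summation formula for the transfer operator.

\subsection{Notation}
Objects attached to $F\times F$ carry a prime. Through the first projection, $G'=\GL_{2n}$ and $\Herm'=M_n$, and $A=(A_1,A_2)$ acts by $A^*\beta A={}^tA_2\beta A_1$. We take $\mu'=(\omega,1)$. Vector groups and unipotent groups carry self-dual measures. Other local measures come from invariant $F$-rational volume forms. Fourier transform on $\Herm$ is $\mathcal F\phi(T)=\hat\phi(T)=\int\phi(Z)\psi(-\tr TZ)dZ$. The action of a measure $h$ by right translations is written $h\star$. The $\psi_N$-coefficient of a function on $[G]$ or $[G']$, at the identity, is written $\mathcal W$.

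\part{Geometric comparison}

\section{Generalities.}

\subsection{Test functions}
Let $\X=\Herm^\times\times^PG$. It is isomorphic to the nilpotent orbit of type $(2^n)$, hence quasi-affine. Its points over a field form a union of orbits $H_\beta\backslash G$. Over a local field, a \emph{test function} is a smooth function on $\Herm^\times\times G$, compactly supported on $\X$, with
$$\Phi(\beta,u(X)m(A)g)=\psi(\tr\beta X)\,\mu(\det A)\,\Phi(A^*\beta A,g).$$
At an unramified place, put $K=G(\oo)$. The \emph{basic function} $\Phi^0$ is the $K$-invariant test function for which $\Phi^0(\cdot,1)$ is the characteristic function of $\Herm^\times(\oo)$.

\subsection{Orbital integrals}
Let $T_n\simeq\mathbb G_m^n$ be the set of diagonal matrices in $\Herm^\times$. The map $(a,x)\mapsto(a,wx)$ identifies $T_n\times N$ with an open subset $\X^\circ\subset\X$, the \emph{regular set}. Put
$$O(a,\Phi)=\int_N\Phi(a,wx)\psi_N(x)^{-1}dx,\qquad\gamma^+(a)=\prod_i\eta(a_i)^{i-1}.$$
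We say that $\Phi$ and $\Phi'$ \emph{match} if $O(a,\Phi')=\gamma^+(a)O(a,\Phi)$ for all $a$. Clearly, every test function supported in one regular set matches a test function supported in the other.

Globally, put $\Theta_\Phi(g)=\sum_{x\in\X(F)}\Phi(xg)$. The relative trace formula is the functional $\mathcal W(\Theta_\Phi)$. If one factor of $\Phi=\otimes\Phi_v$ has regular support, it unfolds to
\begin{equation}\label{geom}
\mathcal W(\Theta_\Phi)=\sum_{a\in T_n(F)}\prod_vO(a,\Phi_v).
\end{equation}

\subsection{Statement of the fundamental lemma}
For $v\notin S$, let $\mathcal H_v$ be the algebra of spherical functions on $\GL_{2n}(E_v)$ supported on integral matrices. Under the Satake isomorphism it is generated by the complete symmetric functions $h_l$, one family for each place of $E$ over $v$. Define homomorphisms $b,b'$ from $\mathcal H_v$ to the spherical Hecke algebras of $G$ and $G'$ by
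$$\widehat{b(h)}(\pi_v)=\hat h(\Pi_v\otimes\mu_v^c),\qquad\widehat{b'(h)}(\tau_v)=\hat h(\tau_{v,E}).$$

\begin{theorem}\label{FL}
For $v\notin S$ and $h\in\mathcal H_v$, the functions $b(h)\star\Phi^0$ and $b'(h)\star\Phi'^0$ match.
\end{theorem}

Since $\prod_v\gamma^+_v(a)=1$ for rational $a$, \eqref{geom} gives:

\begin{corollary}\label{RTF}
Let $\Phi,\Phi'$ be basic outside of $S$, and matching with regular support at the places of $S$. Then $\mathcal W(b(h)\star\Theta_\Phi)=\mathcal W(b'(h)\star\Theta_{\Phi'})$ for all $h\in\otimes'_{v\notin S}\mathcal H_v$.
\end{corollary}

\section{Proof of the fundamental lemma.}

In this section $F$ is a completion outside of $S$, with uniformizer $\varpi$ and residue field of order $q$. We put $\epsilon=\eta(\varpi)$ and write $v(\beta)=\operatorname{val}\det\beta$.

We may assume that $\mu=1$. Indeed, at an inert place $\mu=\alpha\circ N_{E/F}$ and $\omega=\alpha^2$, with $\alpha$ unramified. Multiplication by $\alpha(\det\beta)$ on $\X$, and by $\alpha(\det\beta)\alpha(\det g)^{-1}$ on $\X'$, removes the characters and twists $h$ by $\mu\circ\det$ on both sides. At a split place, multiplication by $\mu_2(\det g)$ turns test functions for $\mu=(\mu_1,\mu_2)$ into test functions for $\mu'$, with the same orbital integrals. The theorem then says that the operators with Satake transforms $\hat h(\tau,\tau^\vee\otimes\omega)$ and $\hat h(\tau,\tau)$ agree on $\Phi'^0$. The same twist reduces this to $\omega=1$.

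\subsection{Kloosterman integrals}
For $\phi\in\mathcal S(\Herm)$ and $a\in T_n$ put
$$\Omega^+(\phi,a)=\int_{N_n(E)}\phi(\nu a\nu^*)\psi_n(\nu)d\nu,\quad
\Omega^-(\phi,a)=\int_{N_n(E)}\phi(\nu^{*-1}a\nu^{-1})\psi_n(\nu)d\nu,$$
and $\gamma^-(a)=\prod_i\eta(a_i)^{n-i}$. Write $\phi\sim^\pm\phi'$ if $\Omega^\pm(\phi',\cdot)=\gamma^\pm\Omega^\pm(\phi,\cdot)$. The two versions are exchanged by conjugation with the antidiagonal permutation matrix, together with $\psi\mapsto\psi^{-1}$. We use the following known results.
\begin{enumerate}
\item[(K1)] Every $\phi\in\mathcal S(\Herm)$ satisfies $\phi\sim^+\phi'$ for some $\phi'\in\mathcal S(M_n(F))$ \cite{J1}.
\item[(K2)] If $\phi\sim^\pm\phi'$, then $\hat\phi\sim^\mp\hat\phi'$ \cite{J1}. The Weil constant in that reference is $1$ here.
\item[(K3)] Let $f\in C_c^\infty(\GL_n(F))$. If $\Omega^+(f,\cdot)=0$, then every distribution with the equivariance of $\Omega^+$ kills $f$ \cite{J1,J2}. Conversely, if the Bessel distributions $B_\rho$ of all irreducible tempered $\rho$ kill $f$, then $\Omega^+(f,\cdot)=0$ \cite{LM1}.
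\end{enumerate}
By (K3), $\Omega^+$ is injective on the spherical Hecke algebra of $\GL_n(F)$. For $\phi_1,\phi_2\in\mathcal S(M_n(F))$ we write $\phi_1\equiv\phi_2$ if their integrals $\Omega^+$ agree. By (K2), this is equivalent to the agreement of $\Omega^-(\hat\phi_1,\cdot)$ and $\Omega^-(\hat\phi_2,\cdot)$.

Since $wm(\nu)=m(\nu^{*-1})w$, we have
\begin{equation}\label{OOmega}
O(a,\Phi)=\Omega^+(\Phi^U,a),\qquad\Phi^U(\beta)=\int_{\Herm}\Phi(\beta,wu(Y))\psi(-Y_{nn})dY .
\end{equation}

\subsection{An uncertainty principle}
Let $\mathbf 1$ be the characteristic function of $M_n(\oo)$.

\begin{lemma}\label{uncertainty}
Let $\phi\in\mathcal S(M_n(F))$. Suppose that $\Omega^+(\phi,a)=0$ for $v(a)<d$, and that $\Omega^-(\hat\phi,a)=0$ for $v(a)<d'$. If $d+d'>0$, then $\phi\equiv0$. If $d+d'=0$, then $\phi\equiv p*\mathbf 1$ for a spherical function $p$ on $\GL_n(F)$ supported on $v=d$.
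\end{lemma}

\begin{proof}
Let $\phi_l$ be the restriction of $\phi$ to $v=l$. Let $\rho$ be tempered, with conductor exponent $c(\rho)$, and put $t=q^{-s}$. The series $\sum_lB_\rho(\phi_l)(q^{(1-n)/2}t)^l$ is a Godement--Jacquet integral, so it equals $L(s,\rho)R(t)$ with $R$ a Laurent polynomial. By (K3), the exponents of $R$ are at least $d$. The dual integral is formed with the functions $g\mapsto(\hat\phi)_l(g^{-1})$. So by (K3) and the functional equation \cite{GJ}, the exponents of $t^{c(\rho)}R$ are at most $-d'$.

If $d+d'>0$, then $R=0$ for all $\rho$, and $\phi\equiv0$ by (K3). If $d+d'=0$, then $R=0$ for ramified $\rho$, while $R=B_\rho(\phi_d)(q^{(1-n)/2}t)^d$ for unramified $\rho$.

In the second case, let $B_x$ be the Bessel distribution of the unramified principal series with parameter $x$, formed with Jacquet integrals. Then $B_x(\phi_d)$ is a Laurent polynomial in $x$, homogeneous of degree $d$. By the Casselman--Shalika formula, $B_x(1_{\GL_n(\oo)})=\prod_{i\ne j}(1-q^{-1}x_i/x_j)$. On a Zariski dense subset of each divisor $x_i=qx_j$, the principal series has length two and its generic constituent $\rho$ is tempered and ramified. There $B_x$ is a multiple of $B_\rho$, so $B_x(\phi_d)=0$.

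Hence $B_x(\phi_d)/B_x(1_{\GL_n(\oo)})$ is a Laurent polynomial. It is symmetric, because for unitary $x$ it depends only on the representation. It is thus the Satake transform of some $p$ supported on $v=d$. All the above Godement--Jacquet integrals vanish for $\phi-p*\mathbf 1$, and (K3) finishes the proof.
\end{proof}

\subsection{Non-standard test functions}
Here $E$ may be inert or split. For a matrix $Y$, let $q^{\ord Y}$ be the largest absolute value of a minor of $Y$, including the empty minor $1$, with $|\varpi|=q^{-1}$. Put
$$z(x)=\prod_{j=1}^n(1-\epsilon^{j-1}q^{-j}x),\qquad c_\xi=\epsilon^{n-1}q^{-n}\xi^2,$$
$$f_\xi(u(X)m(A)k)=z(\xi^2)^{-1}c_\xi^{\,v(A^*A)/2}\qquad(k\in K).$$
In the inert case $v(A^*A)$ is even; in the split case we take $c_\xi^{1/2}=q^{-n/2}\xi$. We have $f_\xi(wu(Y))=z(\xi^2)^{-1}c_\xi^{\ord Y}$. For each $g$, the function $Y\mapsto f_\xi(wu(Y)g)$ is a formal Laurent series in $\xi$ with coefficients in $\mathcal S(\Herm)$. All integrals below are taken coefficient by coefficient. Put
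$$W_T(g;\xi)=\int_{\Herm}f_\xi(wu(Y)g)\psi(-\tr TY)dY .$$

For $\det T\neq0$, $W_T(1;\xi)$ is the normalized Siegel series. We recall its properties \cite{Ik}, \cite[\S3]{LZ}. It vanishes unless $T$ is integral, and then it is a polynomial in $\xi^2$ with constant term $1$. It satisfies
\begin{equation}\label{FE}
W_T(g;\xi)=\xi^{2v(T)}W_T(g;\xi^{-1})
\end{equation}
for $g=1$, hence for all $g$ by the Iwasawa decomposition. Let $\mathcal A(T)$ be the set of integral $A\in\GL_n(\oo_E)\backslash\GL_n(E)$ with $A^{*-1}TA^{-1}\in\Herm^\times(\oo)$. Then
\begin{equation}\label{count}
W_T(1;\sqrt{-1})=\#\mathcal A(T)\ \ \text{(inert)},\qquad W_T(1;\xi)=\sum_{A\in\mathcal A(T)}\xi^{2v(A_1)}\ \ \text{(split)}.
\end{equation}
The split formula follows by writing $f_\xi$ as a Godement section.

Define
$$\Phi_{\xi,\zeta}(\beta,g)=(q^{-n}\zeta/\xi)^{v(\beta)}\,W_\beta(g;\xi)\,f_\zeta(g).$$
The rule $W_\beta(m(A)g;\xi)=(c_\xi q^{2n})^{-v(A^*A)/2}W_{A^*\beta A}(g;\xi)$ shows that it transforms like a test function. It is a power series in $\zeta$ with constant term $\Phi^0$. Its coefficients are Laurent polynomials in $\xi$ with values in $K$-invariant test functions, and they are invariant under $\xi\mapsto\xi^{-1}$.

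For an unramified character $\kappa$ of $E^\times$, let $\mathcal L(\kappa)$ be the series of Hecke operators on $G$ with Satake transform $L(\frac12,\Pi\otimes\kappa)$. The next lemma is a form of the unramified identity of Piatetski-Shapiro--Rallis \cite{PSR} and Shimura \cite{Sh}.

\begin{lemma}\label{Lfunction}
We have $\mathcal L(\kappa)\star\Phi^0=\Phi_{\xi,\zeta}$ in the following two cases: $E$ is split and $\kappa$ takes the values $\zeta\xi,\zeta/\xi$ on the two uniformizers; or $E$ is inert, $\xi=\sqrt{-1}$ and $\kappa(\varpi)=-\zeta^2$.
\end{lemma}

\begin{proof}
By the symmetry in $\xi$ we need not distinguish $\kappa$ from $\kappa^c$. The spherical section of the doubling method restricts to the $K$-biinvariant function
$$\delta(u(X)m(A))=\kappa(\det A)|\det A|_E^n\,(\kappa(\varpi)q^{-2n})^{\ord\left(\begin{smallmatrix}X&A\\A^*&0\end{smallmatrix}\right)},$$
whose Satake transform is $L(\frac12,\Pi\otimes\kappa)/\prod_{j=1}^{2n}L(j,\kappa|_F\,\eta^j)$ \cite{Li}. The exponent is unchanged by $X\mapsto X+ZA^*+AZ^*$ for $Z\in M_n(\oo_E)$. So the integral of $\delta(u(X)m(A))$ against $\psi(\tr X)$ vanishes unless $A$ is integral. For integral $A$ the exponent is $\ord X$, and the Siegel series at $T=-1$ gives the factor $\prod_{j=n+1}^{2n}L(j,\kappa|_F\,\eta^j)^{-1}$. Thus, for every $K$-invariant test function $\Phi$,
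$$(\mathcal L(\kappa)\star\Phi)(1,1)=\prod_{j=1}^nL(j,\kappa|_F\,\eta^j)\int_{\GL_n(E)\cap M_n(\oo_E)}\Phi(A^*A,1)\kappa(\det A)d^\times A .$$
The function $\Phi^0$ is supported on a single $K$-orbit. The inner product of $K$-invariant functions on $\X$ is computed on $\Herm^\times$, against $|\det\beta|^{-n}$ times the invariant measure. Taking adjoints gives
$$(\mathcal L(\kappa)\star\Phi^0)(\beta,1)=\prod_{j=1}^nL(j,\kappa|_F\,\eta^j)\cdot|\det\beta|^n\sum_{A\in\mathcal A(\beta)}\kappa(\det A).$$
In both cases the product equals $z(\zeta^2)^{-1}$, and \eqref{count} finishes the proof.
\end{proof}

In the split case the lemma shows that $\mathcal L(\kappa)\star\Phi'^0$ is symmetric in the two values of $\kappa$. Setting one of them equal to zero, we obtain
\begin{equation}\label{selfdual}
h_l(\tau)\star\Phi'^0=h_l(\tau^\vee)\star\Phi'^0\qquad(l\ge0),
\end{equation}
where operators are denoted by their Satake transforms. This proves Theorem \ref{FL} at split places.

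From now on $E$ is inert. Lemma \ref{Lfunction} and \eqref{selfdual} give, for $\xi=\sqrt{-1}$,
\begin{equation}\label{generating}
\Phi_{\xi,\zeta}=\sum_{l\geq0}(-\zeta^2/q)^l\,b(h_l)\star\Phi^0,\qquad
\Phi'_{\xi,\zeta}=\sum_{l\geq0}(-\zeta^2/q)^l\,b'(h_l)\star\Phi'^0 .
\end{equation}

\subsection{The transfer operator}
For $g\in G$ put
$$C_g(Z)=\int_{\Herm}f_\xi(wu(Y+Z)g)\,f_\zeta(wu(Y)g)\,\psi(-Y_{nn})dY .$$
This is a Laurent series in $\xi,\zeta$ with coefficients in $\mathcal S(\Herm)$. For a compactly supported measure $h$ on $G$, let $C_h$ be the integral of $C_g$ against $h$. Define $C'_{h'}$ similarly. With $e=\operatorname{diag}(0,\dots,0,1)$, we have
\begin{equation}\label{product}
\hat C_g(T)=W_T(g;\xi)\,W_{e-T}(g;\zeta).
\end{equation}
Let $\iota\phi(X)=c_\xi^{-v(X)}\phi(X^{-1})$ and $\mathcal G=\mathcal F\circ\iota\circ\mathcal F$. For $n=1$ this is an operator of the kind used in \cite{Sa}, and \eqref{product} has the two singular points of the torus trace formula.

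\begin{proposition}\label{transfer}
We have $(h\star\Phi_{\xi,\zeta})^U(\beta)=(q^{-n}\zeta/\xi)^{v(\beta)}\,\mathcal G\hat C_h(\beta)$. If $C_h\sim^+C'_{h'}$, then $h\star\Phi_{\xi,\zeta}$ and $h'\star\Phi'_{\xi,\zeta}$ match.
\end{proposition}

\begin{proof}
Put
$$\mathcal E_g(X)=\int_{\Herm}f_\xi(wu(X)wu(Y)g)\,f_\zeta(wu(Y)g)\,\psi(-Y_{nn})dY .$$
In each coefficient of $\zeta$ the variable $Y$ stays in a compact set, so $\mathcal E_g$ has coefficients in $\mathcal S(\Herm)$. By definition, $(h\star\Phi_{\xi,\zeta})^U(\beta)=(q^{-n}\zeta/\xi)^{v(\beta)}\hat{\mathcal E}_h(\beta)$. For invertible $X$ we have $wu(X)w=u(\ast)m(-X^{-1})wu(-X^{-1})$. Hence $\mathcal E_h(X)=c_\xi^{-v(X)}C_h(-X^{-1})$, which is the first assertion.

It follows that $\Omega^-(\mathcal E_h,a)=c_\xi^{-v(a)}\Omega^+(C_h,-a^{-1})$. Now $c_\xi/c'_\xi=\epsilon^{n-1}$ and $\gamma^+(a)\gamma^-(a)=\epsilon^{(n-1)v(a)}$. So $C_h\sim^+C'_{h'}$ implies $\mathcal E_h\sim^-\mathcal E'_{h'}$. We conclude by (K2) and \eqref{OOmega}.
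\end{proof}

\subsection{Functional equation}
Consider series $D=\sum D_{ij}\xi^i\zeta^j$, with $i,j$ bounded below and $D_{ij}\in\mathcal S(M_n(F))$ taken modulo $\equiv$. Call $D$ \emph{admissible} if:
\begin{enumerate}
\item[(a)] $\Omega^+(D_{ij},a)=0$ when $2v(a)<-(i+j)$;
\item[(b)] $\Omega^-(\hat D_{ij},a)$ is unchanged by $i\mapsto2v(a)-i$, and, when $\det(e-a)\neq0$, by $j\mapsto2v(e-a)-j$.
\end{enumerate}

Every $C'_{h'}$ is admissible, and so is the transfer by (K1) of every $C_h$. Condition (b) follows from \eqref{FE} and \eqref{product}, since $\nu^{*-1}e\nu^{-1}=e$. For (a), stack the lower halves of $wu(Y+Z)g$ and $wu(Y)g$ into a square matrix. The norm of its determinant is $(\det Z)^2$. Suppose that the Iwasawa decompositions of the two elements have Levi parts $m(A)$ and $m(B)$. Then the matrix is $\operatorname{diag}(A^{*-1},B^{*-1})$ times an integral one, so $2v(Z)\ge-v(A^*A)-v(B^*B)$. The factors $z^{-1}$ only increase $i$ and $j$.

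Let $\mathcal M_l$, for $l\ge0$, be the space of spherical functions on $\GL_n(F)$ supported on integral matrices with $v=l$. We regard its elements as measures on $G'$ through $A\mapsto m(A,1)$.

\begin{proposition}\label{classification}
Every admissible series equals $C'_p$ for some $p\in\bigoplus_{l\ge0}\mathcal M_l$. If $O(\cdot,p\star\Phi'^0)=0$, then $p=0$.
\end{proposition}

\begin{proof}
Let $D\neq0$ be admissible. Choose $\phi=D_{ij}\not\equiv0$ with $i+j$ minimal. Put $\phi_1(Z)=\psi(Z_{nn})\phi(-Z)$, so that
\begin{equation}\label{shift}
\Omega^+(\phi_1,a)=\psi(a_n)\Omega^+(\phi,-a),\qquad\Omega^-(\hat\phi_1,a)=\Omega^-(\hat\phi,e-a).
\end{equation}
By (b) and minimality, $\Omega^-(\hat\phi,\cdot)$ is supported on $v\ge i$, and $\Omega^-(\hat\phi_1,\cdot)$ on $v\ge j$. (At the points with $a_n=1$ use local constancy.) Apply Lemma \ref{uncertainty} to both functions, with $d=-(i+j)/2$. It gives first $i=j$, and then $\phi\equiv p*\mathbf 1$ and $\phi_1\equiv p_1*\mathbf 1$, with $p,p_1$ spherical and supported on $v=d$. Restricting \eqref{shift} to $v(a)=d$, we get
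\begin{equation}\label{phase}
\Omega^+(p_1,a)=\psi(a_n)\Omega^+(p,a).
\end{equation}

We claim that $p$ is supported on integral matrices. Let $q^t$ be the largest absolute value of a matrix entry on the supports of $p$ and $p_1$, and suppose that $t\ge1$. Take $|a_n|=q^t$. In the integral defining $\Omega^+(p,a)$, the last columns of both unipotent variables must then be integral. Therefore $\Omega^+(p,a)$ is the Kloosterman integral, at $(a_1,\dots,a_{n-1})$, of the spherical function $Z\mapsto p(\operatorname{diag}(Z,\varpi^{-t}))$ on $\GL_{n-1}(F)$. The same holds for $p_1$. One of these two spherical functions is non-zero, by the Cartan decomposition, so its Kloosterman integral is not identically zero. Both integrals are independent of $a_n$ on the set $|a_n|=q^t$, whereas $\psi(a_n)$ is not constant there. This contradicts \eqref{phase}. Hence $d\ge0$ and $p\in\mathcal M_d$.

For integral $A\in\GL_n(F)$ with $v(A)=d$ we have
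$$f_\xi(wu(Y)m(A,1))=(q^{-n/2}\xi)^{-d}\big(\mathbf 1(A^{-1}Y)+O(\xi^2)\big).$$
So the lowest term of $C'_p$ is $(\xi\zeta)^{-d}\,p*\mathbf 1$. Subtracting $C'_p$ from $D$ therefore increases the minimal value of $i+j$. For a non-zero admissible series we have just seen that this value is at most $0$. So we reach the zero series after finitely many steps.

For the second assertion, take $A$ as above and put $Y'=A^{-1}Y$. Then
$$\Phi'^0(\beta,wu(Y)m(A,1))=\Phi'^0(A^{-1}\beta,wu(Y')),$$
which vanishes unless $v(\beta)=d-2\ord Y'$. So for $p\in\mathcal M_d$ the function $(p\star\Phi'^0)^U$ is supported on $v\le d$, and on $v=d$ it equals $q^{-nd}p$. Apply this to the top component of $p\in\bigoplus\mathcal M_l$, and use the injectivity of $\Omega^+$ on spherical functions.
\end{proof}

\subsection{Completion of the proof}
For $h\in\mathcal H_v$, Proposition \ref{classification} provides $p_h\in\bigoplus\mathcal M_l$ with
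$$C_{b(h)}\sim^+C'_{b'(h)+p_h}.$$
For $h=1$ neither $C_{b(h)}$ nor $C'_{b'(h)}$ has negative exponents, so $p_h\in\mathcal M_0$. Their constant terms are the characteristic functions of the integral matrices, whose Kloosterman integrals at $a=1$ equal $1$. Hence $p_h=0$, and Proposition \ref{transfer} shows that $\Phi^0$ and $\Phi'^0$ match.

Suppose now that Theorem \ref{FL} holds for some $h$. By Proposition \ref{transfer}, $b(h)\star\Phi_{\xi,\zeta}$ matches $(b'(h)+p_h)\star\Phi'_{\xi,\zeta}$. The constant term in $\zeta$ gives $O(\cdot,p_h\star\Phi'^0)=0$, so $p_h=0$. Setting $\xi=\sqrt{-1}$ and using \eqref{generating}, we see that the theorem holds for $h\cdot h_l$, for every $l$. The $h_l$ generate $\mathcal H_v$, so Theorem \ref{FL} follows. \qed

\part{Spectral analysis.}

\section{Isolation by Rankin--Selberg operators.}

\subsection{Cuspidal data}
We return to the global setting. Schwartz functions, and functions of uniform moderate growth, on $[G]$ or $[G']$ decompose according to cuspidal data, with components of the same type \cite[Theorem 2.9.4.1]{BPCZ}.

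A generic cuspidal datum has a base change to $E$ \cite{AC,KK}; for $G$ we twist it by $\mu^c$. Let $\mathfrak Y$, resp.\ $\mathfrak Y'$, be the set of generic data of $G$, resp.\ $G'$, whose base change consists of the $\Pi_i\otimes\mu^c$, up to powers of $|\det|$. Then $\mathfrak Y'$ is the finite set of isobaric $\tau$ with $\tau_E\simeq\Pi\otimes\mu^c$. Moreover $\mathfrak Y=\{\pi\}$. Indeed, a datum on a proper Levi subgroup would force some $\Pi_i$ to occur twice. A $\psi_N$-generic cuspidal representation is determined by its base change \cite{Mo1}, and has multiplicity one \cite{Mok}.

\subsection{The limit}
For the ideals $\mathfrak m$ of $E$ prime to $S$, define Hecke operators $h^{(i)}_{\mathfrak m}$ by
$$L^S(s,(\Pi_i\otimes\mu^c)^\vee\times\Sigma)=\sum_{\mathfrak m}\hat h^{(i)}_{\mathfrak m}(\Sigma)\,(N\mathfrak m)^{-s}.$$
Fix $\vartheta\in C_c^\infty(\mathbb R_+^\times)$ with $\int\vartheta(x)dx=1$. For $y\ge1$ put
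$$\mathbf h_y=\prod_{i=1}^k\Big(\frac1y\sum_{\mathfrak m}\vartheta(N\mathfrak m/y)\,h^{(i)}_{\mathfrak m}\Big).$$
By Mellin inversion, as $y\to\infty$,
\begin{equation}\label{residue}
\hat{\mathbf h}_y(\Pi\otimes\mu^c)\longrightarrow\prod_i\operatorname{Res}_{s=1}L^S(s,\Pi_i^\vee\times\Pi)\neq0 .
\end{equation}

\begin{proposition}\label{isolation}
If $\Phi$ is basic outside of $S$, then $\mathcal W\big(b(\mathbf h_y)\star(\Theta_\Phi-\Theta_{\Phi,\mathfrak Y})\big)\to0$ as $y\to\infty$. The same holds on $G'$, with $b'$ and $\mathfrak Y'$.
\end{proposition}

\begin{proof}
The two cases are identical. By the Dixmier--Malliavin theorem we may assume that $\Phi=f\star\Phi_1$, with $f\in C_c^\infty(G(F_S))$. On $K^S$-invariant functions we have $\mathcal W(f\star\cdot)=\langle\cdot,\varphi\rangle$, for a Poincar\'e series $\varphi\in C_c^\infty([G])$. It has no component along non-generic cuspidal data. Put $\varphi_1=\varphi-\varphi_{\mathfrak Y}$. Since $\Theta_{\Phi_1}$ has moderate growth, it suffices to prove that $b(\mathbf h_y)^*\star\varphi_1\to0$ in the Schwartz space of $[G]$.

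Let $\sigma$ occur in the Plancherel decomposition of $\varphi_1$, with infinitesimal character $\lambda_\sigma$. Its base change $\Sigma$ is a sum of unitary cuspidal representations, twisted by powers of $|\det|$ with bounded real parts. Their conductors at the finite places are bounded. Indeed, the level of $\varphi_1$ allows only finitely many Bernstein components, and base change is compatible with $\gamma$-factors, which are multiplicative.

The datum of $\sigma$ is not in $\mathfrak Y$. So for some $i$ no twist of $\Pi_i\otimes\mu^c$ by a power of $|\det|$ occurs in $\Sigma$, and the $i$-th $L$-function is entire. In the $i$-th factor of $\hat{\mathbf h}_y(\Sigma)$ we move the Mellin contour far to the left, using the functional equation and the convexity bound. The other factors are trivially $O(y^C)$, for a fixed $C$. Thus for each $A$ there is $B$ with
$$|\hat{\mathbf h}_y(\Sigma)|\ll y^{-A}(1+\|\lambda_\sigma\|)^B .$$
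The last factor is absorbed by applying elements of the center of the enveloping algebra to $\varphi_1$. Hence every derivative $\varphi_y=b(\mathbf h_y)^*\star D\varphi_1$ satisfies $\|\varphi_y\|_2\ll y^{-A}$, for all $A$.

On the other hand, the total mass of $b(\mathbf h_y)$ and the height of its support are bounded by a power of $y$. Let $\mathrm{ht}$ be a height function on $[G]$. As $\varphi_1$ is a Schwartz function, $\|\mathrm{ht}^{2m}\varphi_y\|_2\ll y^{C_m}$ for each $m$. By the Cauchy--Schwarz inequality,
$$\|\mathrm{ht}^m\varphi_y\|_2^2\le\|\varphi_y\|_2\,\|\mathrm{ht}^{2m}\varphi_y\|_2\longrightarrow0 .$$
These seminorms define the topology of the Schwartz space.
\end{proof}

\section{The split side.}

\subsection{Cuspidal representations}
Let $\rho$ be a cuspidal representation of $\GL_{2m}(\A)$ with central character $\omega^m$. By \cite{JS}, its Shalika period $\mathcal P$ is non-zero if and only if $L^S(s,\rho,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$. The residues of the Jacquet--Shalika and Rankin--Selberg integrals give (cf.\ \cite[\S4]{LM2})
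\begin{equation}\label{JS}
\begin{aligned}
\mathcal P(\varphi)&=\frac{L^S(s,\rho,\wedge^2\otimes\omega^{-1})}{\prod_{i=0}^{m-1}\zeta_F^S(s+i)}\bigg|_{s=1}\prod_{v\in S}\ell_v^{JS}(W_v),\\
\langle\varphi,\varphi\rangle&=\frac{L^S(s,\rho\times\rho^\vee)}{\prod_{i=0}^{2m-1}\zeta_F^S(s+i)}\bigg|_{s=1}\prod_{v\in S}[W_v,W_v].
\end{aligned}
\end{equation}
Here $[W,W]$ is the integral of $|W|^2$ over the mirabolic subgroup modulo its maximal unipotent subgroup. The Shalika functional $\ell^{JS}_v$ is defined by $Z(1,W,\phi)=\hat\phi(0)\ell_v^{JS}(W)$, where $Z(s,W,\phi)$, for $\phi\in\mathcal S(F_v^m)$, is the local integral of \cite{JS}.

\subsection{Local relative characters}\label{ssI}
Choose rational coordinates on $G'$ in which $(N',\psi_N)$ is the standard Whittaker datum. A point of $\X'$ is an $n$-dimensional subspace $L$ of $\mathbb V=F^{2n}$, together with an isomorphism $\beta:L\to\mathbb V/L$. As base point take the span of the odd basis vectors, with $e_{2i-1}\mapsto e_{2i}$. Let $(H,\theta)$ be its Shalika subgroup.

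Let $\tau=\tau_1\boxplus\dots\boxplus\tau_r\in\mathcal T(\pi)$, and let $Q$ be the corresponding standard parabolic, with Levi subgroup $M$. Then $H\cap M$ is the product of the Shalika subgroups of the blocks, and the modulus character of $H\cap Q$ is the restriction of $\delta_Q^{1/2}$. Realize $\tau_v$ by induction from the Whittaker models of the $\tau_{j,v}$. It has an induced inner product, a Jacquet functional $\mathcal W_v$, and the Shalika functional
$$J_v(f)=\int_{(H\cap Q\backslash H)(F_v)}(\otimes_j\ell_v^{JS})(f(h))\,\theta(h)^{-1}dh .$$
Its convergence is part of the next proof. It is non-zero, because the $H$-orbit of the identity in $Q\backslash G'$ is locally closed. With $f$ running over an orthonormal basis, put
$$I_{\tau,v}(\Phi')=\sum_f\Big(\int_{(H\backslash G')(F_v)}\Phi'(g)\overline{J_v(\tau_v(g)f)}\,dg\Big)\mathcal W_v(f).$$

\begin{proposition}\label{split}
Let $\tau\in\mathfrak Y'$, and let $\Phi'$ be basic outside of $S$. If $\tau\notin\mathcal T(\pi)$, then $\Theta_{\Phi',\tau}=0$. Otherwise $\Theta_{\Phi',\tau}$ is an automorphic form in $\tau$, and
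$$\mathcal W(\Theta_{\Phi',\tau})=\frac{2^{-r}}{L^S(1,\tau,\Sym^2\otimes\omega^{-1})}\prod_{v\in S}I_{\tau,v}(\Phi'_v).$$
\end{proposition}

\begin{proof}
The central characters of the $\tau_j$ are trivial on $\mathbb R_+^\times$. The base changes of different $\tau_j$ have no constituent in common. Since the $\Pi_i$ are conjugate self-dual, $\tau_j^\vee\otimes\omega$ has the same base change as $\tau_j$. Hence $\tau_j^\vee\otimes\omega\not\simeq\tau_i$ for $i\ne j$.

We compute the $\otimes\tau_j$-component of the constant term of $\Theta_{\Phi'}$ along $Q$, by pairing with pseudo-Eisenstein series. The pairing converges absolutely, and unfolds to a sum over the $Q(F)$-orbits of pairs $(L,\beta)$.

The flag of $Q$, with graded pieces $\mathbb V_j$, induces filtrations on $L$ and on $\mathbb V/L$. Split them simultaneously: $L=\bigoplus L_{ij}$, where $L_{ij}$ has degree $i$ and $\bar L_{ij}=\beta(L_{ij})$ has degree $j$. If $L_{ij}\neq0$ for some $i<j$, the Shalika character is non-trivial on $\Hom(\bar L_{ij},L_{ij})$. This group lies in the unipotent radical of $Q$, so the orbit contributes zero.

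Otherwise, the stabilizer in $Q$ preserves a filtration of each $\mathbb V_j$, with successive quotients
$$L_{j1},\dots,L_{jj},\ \bar L_{jj},\dots,\bar L_{rj}.$$
Its unipotent radical maps onto the unipotent radical of the corresponding parabolic subgroup of $M$. The character is non-trivial only on the blocks $\Hom(\bar L_{jj},L_{jj})$. By cuspidality, the orbit contributes zero unless each $\mathbb V_j$ is either $L_{jj}\oplus\bar L_{jj}$ or a single one of the other quotients. If $\mathbb V_j=L_{ji}$ with $i<j$, then $\mathbb V_i=\bar L_{ji}$. The integral over the diagonal $\GL(L_{ji})$ then vanishes, because $\tau_i\not\simeq\tau_j^\vee\otimes\omega$.

Only the orbit of the base point remains, and it involves the Shalika periods of all $\tau_j$. This applies to every ordering of the $\tau_j$, and proves the first assertion.

Let $\tau\in\mathcal T(\pi)$. The center of $M$ lies in $H$. So the component of the constant term is a vector $f_{\Phi'}$ of the representation induced from $\otimes\tau_j$, with exponent zero. It is characterized by
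\begin{equation}\label{fPhi}
\langle f_{\Phi'},f\rangle=2^{-r}\int_{(H\backslash G')(\A)}\Phi'(g)\overline{\int_{(H\cap Q\backslash H)(\A)}(\otimes_j\mathcal P)(f(hg))\theta(h)^{-1}dh}\ dg .
\end{equation}
The adelic homogeneous spaces here carry quotients of Tamagawa measures. A block of size $2m$ contributes the factor $\frac12$, which is the ratio of the Tamagawa numbers of $\mathrm{PGL}_m$ and $\mathrm{PGL}_{2m}$.

All cuspidal components of $\Theta_{\Phi',\tau}$ thus have exponent zero, so it is an automorphic form. By \cite{Fr} it is a sum of derivatives at zero of Eisenstein series induced from $\otimes\tau_j$. The $\tau_j$ are distinct, so such a sum is determined by the component just computed. Therefore $\Theta_{\Phi',\tau}$ is the Eisenstein series of $f_{\Phi'}$ at zero.

The inner integral of \eqref{fPhi} is an absolutely convergent Euler product, with local factors $J_v$. Its unramified factors equal $1$. By induction in stages it is enough to check this for $r=2$, where the integral reduces to one over $X\in\Hom(\bar L_{11},L_{22})$. By the Cartan decomposition we may take $X$ diagonal. A spherical Shalika function vanishes at $\operatorname{diag}(A,B)$ unless $AB^{-1}$ is integral. The Iwasawa decomposition in $\mathrm{SL}_2$ then shows that only integral $X$ contribute.

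The Whittaker coefficient of the Eisenstein series is $\prod_{v\in S}\mathcal W_v$ divided by $\prod_{i<j}L^S(1,\tau_i\times\tau_j^\vee)$. Now insert \eqref{JS} in \eqref{fPhi}. The values of $\zeta^S_F$ cancel against the unramified volumes of $H\cap Q\backslash G'$ and $Q\backslash G'$. What remains in the denominator is
$$\prod_jL^S(1,\tau_j,\Sym^2\otimes\omega^{-1})\prod_{i<j}L^S(1,\tau_i\times\tau_j^\vee)=L^S(1,\tau,\Sym^2\otimes\omega^{-1}).\qedhere$$
\end{proof}

Apply Corollary \ref{RTF} to $\mathbf h_y$ and let $y\to\infty$. By \eqref{residue} and Propositions \ref{isolation} and \ref{split}, for all $\Phi,\Phi'$ as in that corollary,
\begin{equation}\label{identity}
\mathcal W(\Theta_{\Phi,\pi})=\sum_{\tau\in\mathcal T(\pi)}\frac{2^{-r}}{L^S(1,\tau,\Sym^2\otimes\omega^{-1})}\prod_{v\in S}I_{\tau,v}(\Phi'_v).
\end{equation}

\section{The period formulas.}

\subsection{Whittaker periods}
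Normalize the inner product on the Whittaker model of $\pi_v$ by
$$\int_N\langle\pi_v(x)W,W\rangle\psi_N(x)^{-1}dx=|W(1)|^2,$$
the integral being regularized as in \cite{LM2}. Morimoto's theorem \cite[Theorem 1.1]{Mo2} states that
\begin{equation}\label{LM}
\langle\varphi,\varphi\rangle=2^{k-1}\frac{L^S(1,\pi,\Ad)}{\Delta_{2n}^S}\prod_{v\in S}\langle W_v,W_v\rangle .
\end{equation}
Here $L(s,\pi,\Ad)$ is the Asai $L$-function of $\Pi$. So for $\tau\in\mathcal T(\pi)$,
\begin{equation}\label{Asai}
L^S(s,\pi,\Ad)=L^S(s,\tau,\Sym^2\otimes\omega^{-1})\,L^S(s,\tau,\wedge^2\otimes\omega^{-1}\eta).
\end{equation}
Both factors are finite, non-zero and real at $s=1$.

\subsection{Relative characters on the regular set}
By a \emph{relative character} of an irreducible generic representation of $G(F_v)$ we mean the composition of its Whittaker functional with a continuous equivariant map from test functions to the representation. By Frobenius reciprocity, the restriction of a relative character of $\pi_v$ to the orbit $H_\beta\backslash G$ has the form
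$$\mathcal J_\ell(\Phi)=\sum_W\Big(\int_{(H_\beta\backslash G)(F_v)}\Phi(\beta,g)\overline{\ell(\pi_v(g)W)}\,dg\Big)W(1)$$
for a unique $\ell\in\Hom_{H_\beta}(\pi_v,\theta_\beta)$. Here $W$ runs over an orthonormal basis, and the integral is over the $G(F_v)$-orbit of $\beta$.

\begin{lemma}\label{density}
A finite sum of relative characters, on $\X(F_v)$ or $\X'(F_v)$, which vanishes on the regular set is zero. In particular, non-zero relative characters of non-isomorphic representations are linearly independent on the regular set.
\end{lemma}

\begin{proof}
We first show that every Borel orbit outside of the regular set contains a point $x$ whose stabilizer $N_x$ is not contained in $[N,N]$. If the orbit lies over a non-open Bruhat cell of $P\backslash G$, the corresponding Weyl conjugate of the unipotent radical of $P$ contains a simple root subgroup. This subgroup fixes $x$. Over the open cell we may take $x=(\beta,w)$, with $\beta$ monomial and not diagonal. Let $i$ be a descent of its permutation, and let $Y$ be supported at the entry $(i,i+1)$. Then $Y-\beta Y^*\beta^{-1}$ lies in the Lie algebra of $N_x$, and has a non-zero $(i,i+1)$-entry for suitable $Y$.

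The conjugates of $\psi_N$ by the torus are Zariski dense among the characters of $N$. So $\psi_N$ agrees with the Shalika character on the stabilizer only along a proper subvariety of the orbit. At a finite place the first assertion now follows from \cite[Theorem A]{AGK}. That theorem says that no non-zero equivariant distribution with nilpotent wave front set is supported on orbits with this property. The wave front condition holds by \cite{AGS}.

At an Archimedean place we argue as in \cite{AG}. The distribution is finite under the center of the enveloping algebra. So the characteristic variety of the $D$-module it generates lies in the union of the conormal bundles of the finitely many Borel orbits. By Bernstein's inequality, the Zariski closure of its support is a union of orbits. On an orbit that is open in this closure, the support is confined to the above proper subvariety, since $N_x$ acts unipotently on transversal derivatives. Hence the support is empty.

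The second assertion follows because Whittaker models of non-isomorphic representations are linearly independent.
\end{proof}

\begin{proposition}
Let $\tau\in\mathcal T(\pi)$, let $v$ be any place, and let $\beta\in\Herm^\times(F_v)$. There is a unique $\ell=\ell^\beta_{\tau,v}\in\Hom_{H_\beta}(\pi_v,\theta_\beta)$ such that
\begin{equation}\label{bessel}
\mathcal J_\ell(\Phi_v)=I_{\tau,v}(\Phi'_v)
\end{equation}
for all matching $\Phi_v,\Phi_v'$ of regular support with $\Phi_v$ supported on the orbit of $\beta$.
\end{proposition}

\begin{proof}
Enlarge $S$ so that $v\in S$ and the elements of $\mathcal T(\pi)$ are pairwise non-isomorphic over $S\smallsetminus\{v\}$. By Lemma \ref{density}, there is a test function with regular support at these places on which $\otimes_{u\ne v}I_{\tau,u}$ equals $1$, while the distributions of the other elements of $\mathcal T(\pi)$ vanish. Fix it, together with a matching function. Then \eqref{identity} says that $I_{\tau,v}(\Phi'_v)$ is a constant multiple of $\mathcal W(\Theta_{\Phi,\pi})$. As a functional of $\Phi_v$, the latter is a relative character of $\pi_v$. Uniqueness follows from Lemma \ref{density}.
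\end{proof}

\subsection{Shalika periods}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta\in\Herm^\times(F)$ be unimodular outside of $S$. Let $\Phi_S$ be supported on the regular part of the $G(F_S)$-orbit of $\beta$. By the Hasse principle for Hermitian forms, only the rational orbit of $\beta$ contributes to $\Theta_\Phi$. The groups $G$ and $H_\beta$ both have Tamagawa number $2$, and their unramified volumes are $(\Delta^S_{2n})^{-1}$ and $(\Delta_n^S)^{-1}$. So for $\varphi\in\pi$ spherical outside of $S$,
$$\langle\Theta_\Phi,\varphi\rangle=\frac{\Delta_n^S}{\Delta_{2n}^S}\int_{H_\beta(F_S)\backslash G(F_S)}\Phi_S(\beta,g)\overline{\mathcal P_\beta(\pi(g)\varphi)}\,dg .$$
Regard $\mathcal P_\beta$ as a functional on the Whittaker model of $\pi_S$. By \eqref{LM},
$$\mathcal W(\Theta_{\Phi,\pi})=\frac{\Delta_n^S}{2^{k-1}L^S(1,\pi,\Ad)}\,\mathcal J_{\mathcal P_\beta}(\Phi_S).$$
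Compare this with \eqref{identity}, using \eqref{bessel} and \eqref{Asai}. The two sides of \eqref{eqmain} have the same relative character on the regular set. By Lemma \ref{density}, applied one place at a time, they are equal. This proves (ii), and shows that all $\mathcal P_\beta$ vanish if $\mathcal T(\pi)=\emptyset$.

If $\mathcal T(\pi)\neq\emptyset$ and $S$ is large, Lemma \ref{density} shows that the right side of \eqref{identity} is not identically zero. Then $\Theta_{\Phi,\pi}\ne0$ for some $\Phi$, so some $\mathcal P_\beta$ is non-zero on $\pi$.
\end{proof}

\subsection{The formula of Waldspurger}
Realize the Weil representation of $G\times\U(V)$ on $\mathcal S(V^n)$, with $u(X)$ acting at $x$ by $\psi(\tr X\operatorname{Gram}(x))$. Let $\Xi(\phi,f)\in\pi$ be the theta lift of $f\in\sigma$. Factor the inner product of $\sigma$ over the places of $S$. Normalize the local lifts $\Xi_v:\mathcal S(V_v^n)\otimes\sigma_v\to\pi_v$, up to a phase, by
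$$\|\Xi_v(\phi,f)\|^2=\int_{\U(V_v)}\langle h\phi,\phi\rangle\langle\sigma_v(h)f,f\rangle dh .$$

Let $x_0\in V^n$ be a basis of $V_1$, with Gram matrix $\beta$. The coinvariants of $\mathcal S(V_v^n)$ for the character $u(X)\mapsto\psi(\tr\beta X)$ are the Schwartz functions on the orbit $\U(V_v)x_0$. By Frobenius reciprocity (cf.\ \cite{CG}), there is a unique $p_{\tau,v}\in\Hom_{\U(V_1)\times\U(V_2)}(\sigma_v,\chi\circ\det\boxtimes1)$ with
\begin{equation}\label{pdef}
\ell^\beta_{\tau,v}(\Xi_v(\phi,f))=\int_{\U(V_{2,v})\backslash\U(V_v)}\phi(h^{-1}x_0)\,p_{\tau,v}(\sigma_v(h)f)\,dh .
\end{equation}

\begin{proof}[Proof of Theorem \ref{wald}]
In the Whittaker model we have $\Xi=c_0\otimes_{v\in S}\Xi_v$, for a constant $c_0$. With our measures, the Rallis inner product formula \cite{Ya} reads
$$\|\Xi(\phi,f)\|^2=\frac{L^S(\frac12,\Pi)}{4(\Delta^S_{2n})^2}\prod_{v\in S}\|\Xi_v(\phi_v,f_v)\|^2 .$$
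One factor $\Delta_{2n}^S$ comes from the unramified doubling integrals, and the other from the unramified volume of $\U(V)$. The factor $4$ comes from replacing Tamagawa measures by probability measures. Together with \eqref{LM}, this gives
$$|c_0|^2=\frac{L^S(\frac12,\Pi)}{2^{k+1}\Delta^S_{2n}L^S(1,\pi,\Ad)} .$$
Unfolding the theta series by Witt's theorem gives
$$\mathcal P_\beta(\Xi(\phi,f))=\frac{\Delta^S_n}{\Delta^S_{2n}}\int_{\U(V_2)(F_S)\backslash\U(V)(F_S)}\phi(h^{-1}x_0)\,\mathcal Q(\sigma(h)f)\,dh .$$
Since $\phi$ is arbitrary at the places of $S$, \eqref{eqmain} and \eqref{pdef} imply
$$\mathcal Q(f)=c_0\frac{\Delta^S_{2n}}{(\Delta^S_n)^2}\sum_{\tau\in\mathcal T(\pi)}2^{k-r-1}L^S(1,\tau,\wedge^2\otimes\omega^{-1}\eta)\prod_{v\in S}p_{\tau,v}(f_v).$$
Taking the square of the absolute value proves the theorem.
\end{proof}

\end{document}
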